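\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\def\cO{\mathcal O}\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cS{\mathcal S}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cI{\mathcal I}\def\cD{\mathcal D}
\def\fI{\mathfrak I}\def\fZ{\mathfrak Z}\def\fp{\mathfrak p}\def\fm{\mathfrak m}
\def\bF{\mathbf F}\def\bM{\mathbf M}\def\bN{\mathbf N}\def\be{\mathbf e}
\def\Qp{\mathbb Q_p}\def\bbP{\mathbb P}\def\bbA{\mathbb A}\def\bbZ{\mathbb Z}
\def\rb{\bar\rho}\def\hot{\mathbin{\widehat\otimes}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\swapnumbers
\newtheorem{Th}[subsubsection]{Theorem}
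\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Pt}[subsubsection]{}

\title{\textbf{A mod $p$ Langlands correspondence in families for $GL_2(F)$:\\ pro-$p$-Iwahori invariants at every tame level}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be odd and let $F$ be any finite extension of $\Qp$. We construct a coherent sheaf of modules over the pro-$p$-Iwahori Hecke algebra of $GL_2(F)$ on the Emerton--Gee stack. Under the Taylor--Wiles hypothesis, we show that its fibres compute the pro-$p$-Iwahori invariants of the representations of $GL_2(F)$ carried by mod $p$ quaternionic eigenforms. The local Galois representation need not be semisimple or generic, and the tame level is arbitrary. We also show that the whole eigenspace is the tensor product of a factor at $p$ with the fibres of the Emerton--Helm families away from $p$.
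\end{abstract}

\tableofcontents

\section*{Introduction}

Let $p$ be an odd prime and $F$ a finite extension of $\Qp$. Put $k=\overline{\mathbb F}_p$ and $\cO=W(k)$. Write $I^{(1)}$ for the pro-$p$-Iwahori subgroup of $GL_2(F)$, $\cH$ for its Hecke algebra over $\cO$, $Z$ for the center of $\cH$, and $\cM$ for the antispherical module.

For $F=\Qp$ and $p\ge5$, P\'epin and Schmidt \cite{PS1} map the special fibre of $\Spec Z$, with the central character fixed, to the Emerton--Gee curve of semisimple Galois representations. They prove that the semisimplified fibres of the push-forward of $\cM$ are the $I^{(1)}$-invariants of Breuil's semisimple correspondence. In \cite{PS2} they extend the morphism to every $F$ and compare it with Grosse-Kl\"onne's bijection for Hecke modules. For $F=\Qp$ and $p\geq5$ there is now a categorical correspondence over the whole Emerton--Gee stack $\cX$ \cite{DEG}.

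For general $F$, the representations that should make up the correspondence are found in spaces of mod $p$ automorphic forms. Their $I^{(1)}$-invariants have been computed when $F$ is unramified and the local Galois representation is generic \cite{EGS,BHHMS}; see \cite{BHHK} for the question of their locality. Here we interpolate these invariants for every $F$. The morphism of \cite{PS1} is replaced by a correspondence
$$\Spec Z\xleftarrow{\ L\ }Y\xrightarrow{\ \vartheta\ }\cX ,$$
in which $Y$ is a stack of Breuil--Kisin modules with tame descent data and $\vartheta$ is proper. With $\lambda$ the Hodge line bundle of $Y$, we set
$$\cS:=\vartheta_*(\lambda\otimes L^*\cM).$$
Let $\cS(\rb)$ be the fibre of $\cS$ at $\rb$. The only points missed by $\vartheta$ are the tr\`es ramifi\'e ones, and for these $\cS(\rb)$ denotes an explicit character of $\cH$, cf.\ \ref{defS}.

Now let $\bF$ be a totally real field of even degree and $\bar r:G_\bF\to GL_2(k)$ a modular representation satisfying the Taylor--Wiles hypothesis. Let $\Sigma$ be any sufficiently large finite set of places prime to $p$. Let $\pi(\bar r)$ be the $\bar r$-eigenspace in the mod $p$ forms on the definite quaternion algebra split at all finite places, with infinite level at $p$ and at $\Sigma$. For $w\in\Sigma$, let $\pi_w$ be the dual of the closed fibre of the Emerton--Helm family over the lifting ring of $\bar r_w$. We prove the following, cf.\ Theorem \ref{main}.

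\medskip\noindent{\bf Theorem.} {\it There is an admissible smooth representation $\pi_p$ of $\prod_{v|p}GL_2(\bF_v)$ such that
$$\pi(\bar r)\cong\pi_p\otimes\bigotimes_{w\in\Sigma}\pi_w
\qquad\text{and}\qquad
\pi_p^{I^{(1)}}\cong\bigotimes_{v|p}\cS(\bar r_v)^\vee ,$$
the second isomorphism being one of Hecke modules.}

\medskip
No semisimplification is taken, and nothing is assumed about the fields $\bF_v$ or about the restriction of $\bar r$ to any finite place. The first isomorphism is a factorization of the kind conjectured in \cite[\S4]{BDJ}; Emerton \cite{Em} obtained one for modular curves from the $p$-adic correspondence for $GL_2(\Qp)$. We do not treat $p=2$, and we do not describe $\pi_p$ beyond its $I^{(1)}$-invariants.

The proof determines a patched module. Diamond \cite{Di} showed that such a module is free over a regular deformation ring. Manning \cite{Ma} introduced the use of self-duality and class groups when the ring is singular at places away from $p$. For freeness at non-minimal levels by another method, see \cite{IKM}. The existence of sheaves on $\cX$ underlying patched modules is conjectured in \cite{EGH}. For unramified $F$, Kansal and Savoie \cite{KS}, building on \cite{LMM}, predicted that the sheaf of a Serre weight is the push-forward of a self-dual line bundle.

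We take Whittaker vectors at $\Sigma$, which gives a self-dual module of rank one over a ring that is in general not normal. Using Ihara's lemma and types, we show that it is invertible in codimension two. It then differs from the expected module by a double cover defined outside codimension three. A purity theorem, which rests on the geometry of Kisin varieties, shows that this cover is trivial.

\section{The correspondence over an arbitrary $p$-adic field}

The field $F$ has uniformizer $\varpi$, ramification index $e$ and residue field of order $q=p^f$. Class field theory sends $\varpi$ to a geometric Frobenius. The cyclotomic character is $\varepsilon$ and its reduction is $\omega$. We abbreviate maximal Cohen--Macaulay to MCM. For maps of excellent rings, ``smooth'' means regular.

\subsection{Hecke parameters and the antispherical module}

\begin{Pt}\label{hecke}
The algebra $\cH$ is generated by the finite diagonal torus and by the operators $S$, $U$ attached to $\mat0110$, $\mat01\varpi0$. Put $z=U^2$. One has $\cH=\prod_\gamma\cH^\gamma$ and $Z=\prod_\gamma Z^\gamma$, where $\gamma=\{\chi,\chi^s\}$ runs over the Weyl orbits of characters of the finite torus \cite{V04}.

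Suppose that $\gamma$ is \emph{regular}, that is $\chi\ne\chi^s$, and let $\be_\gamma$ be the idempotent of $\chi$. Then $\cH^\gamma\cong M_2(Z^\gamma)$ and $Z^\gamma=\cO[x,y,z^{\pm1}]/(xy-qz)$, where $x,y$ act on the image of $\be_\gamma$ as $SU$ and $US$, in some order. Put $\cM^\gamma=\cH\be_\gamma$.

Suppose that $\gamma$ is non-regular. After a twist, $\cH^\gamma$ is the Iwahori--Hecke algebra, with $(S-q)(S+1)=0$. Then $Z^\gamma=\cO[t,z^{\pm1}]$ with $t=US+SU+(1-q)U$. Put
$$\be_+=\tfrac{S+1}{q+1},\quad\be_-=1-\be_+,\quad \mathsf a=\be_-U\be_+,\quad \mathsf b=\be_+U\be_-,\quad\delta=z-\tfrac{t^2}{(q+1)^2}.$$
An $\cH^\gamma$-module $N$ amounts to two $Z^\gamma$-modules $\be_\pm N$, with maps $\mathsf a,\mathsf b$ between them whose composites are both $\delta$. Put $\be_\gamma=\be_+$ and $\cM^\gamma=\cH\be_-$.

The \emph{antispherical module} is $\cM=\bigoplus_\gamma\cM^\gamma$. It is free of rank two over $Z$. If all the maps $\mathsf b$ are bijective on an $\cH$-module $N$, then
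\begin{equation}\label{morita}
N\cong\textstyle\bigoplus_\gamma\cM^\gamma\otimes_{Z^\gamma}\be_\gamma N,\quad\text{naturally in }N.
\end{equation}
\end{Pt}

\begin{Pt}
The anti-involution $g^\iota=\det(g)g^{-1}$ induces one of $\cH$. It fixes $Z$ and $\be_\pm$, and exchanges $\chi$ with $\chi^s$ and $\mathsf a$ with $\mathsf b$. All duals of Hecke modules and of smooth representations are formed using $\iota$. The (smooth) $k$-dual is written $(\cdot)^\vee$.
\end{Pt}

\subsection{Langlands parameters and Breuil--Kisin modules}

\begin{Pt}\label{cegs}
We normalize the classical correspondence by $\mathrm{rec}(\pi\otimes|\det|^{1/2})=\mathrm{WD}(\rho)^{\text{F-ss}}$. \emph{Weight two} means that the Hodge--Tate weights are those of $\varepsilon\oplus1$ at every embedding. An orbit $\gamma$ defines a tame inertial type. Let $\cX$ be the stack of rank two \'etale $(\varphi,\Gamma)$-modules \cite{EG}, and $\cX^\gamma$ its potentially crystalline substack of weight two and type $\gamma$. Let $Y^\gamma$ be the corresponding $p$-adic formal stack of Breuil--Kisin modules with descent data \cite{CEGS1}. We use the following results.
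\begin{itemize}
\item[(G1)] There is a proper morphism $\vartheta:Y^\gamma\to\cX$ with scheme-theoretic image $\cX^\gamma$. Its fibres are the \emph{Kisin schemes} of lattices in a given \'etale $\varphi$-module. Kisin's lifting rings are versal for $\cX^\gamma$. See \cite[5.1.2, 5.2.19]{CEGS1} and \cite[Thm.~4.5]{BBH}.
\item[(G2)] Over such a lifting ring, $\vartheta$ is projective. After inverting $p$ it is an isomorphism of regular schemes \cite{Ki08,Ki09}.
\item[(G3)] These rings have generically reduced special fibre \cite[Thm.~1.3]{CEGS2}.
\item[(G4)] A representation $\rb$ lies on no $\cX^\gamma$ exactly when it is \emph{tr\`es ramifi\'e}, that is, the twist by a character $\eta$ of a tr\`es ramifi\'e extension of $1$ by $\omega$ \cite[Lem.~A.5]{CEGS1}.
\end{itemize}
These statements descend to $\cO$ from the ramified coefficient rings used in the references.
\end{Pt}

\begin{Pt}\label{matrices}
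We describe $Y^\gamma$ by matrices. Let $E_i\in\cO[u]$, for $i\in\bbZ/f$, be the conjugates of the Eisenstein polynomial of $\varpi$. Let $C$ be an $\cO$-algebra in which $p$ is nilpotent, and $\varphi$ the $C$-linear map $u\mapsto u^p$. For non-regular $\gamma$, let $\fI(C)=M_2(C[[u]])$. For regular $\gamma$, let $\fI(C)$ be the subring of matrices $\mat ab{uc}d$. Put $\cI=\fI^\times$ and
$$X_i(C)=\{A\in\fI(C):\det A\in E_i\,C[[u]]^\times\}.$$
Then $Y^\gamma$ is the quotient of $\prod_iX_i$ by $\cI^f$ for the action
$$A_i\longmapsto g_i^{-1}A_i\,\phi_i(g_{i-1}),\qquad\phi_i(g)=T_i\varphi(g)T_i^{-1},\qquad T_i=\diag(u^{n_i},1),$$
where the integers $0\le n_i\le p-1$ depend on $\gamma$. Up to a fixed twist, the \'etale $\varphi$-module has Frobenius matrices $A_iT_i$.

Indeed, for non-regular $\gamma$ the descent datum can be twisted away, and $n_i=0$. For regular $\gamma$, choose eigenbases for the descent datum and conjugate by $\diag(u^{l_i/(q-1)},1)$, where $0<l_i<q-1$ is the exponent at $i$ of the ratio of the two characters. Then $n_i=(pl_{i-1}-l_i)/(q-1)$.
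\end{Pt}

\begin{Pt}\label{Llambda}
For regular $\gamma$, let $x_i,y_i$ be the diagonal entries of $A_i(0)$, so that $x_iy_i$ is $p$ times a unit. They are sections of line bundles on $Y^\gamma$. The tensor product over $i$ of these bundles is trivial, because $g$ and $\phi_i(g)$ have the same diagonal at $u=0$.

Reduction modulo $u$ recovers the crystalline Frobenius of $\rho\otimes\varepsilon^{-1}$. Hence there is a morphism $L:Y^\gamma\to\Spec Z^\gamma$ that gives the classical correspondence on points of characteristic zero. For regular $\gamma$ it is given by $x=\pm\prod x_i$ and $y=\pm\prod y_i$, which fixes the order of $x,y$. For trivial $\gamma$, the functions $t$ and $qz$ are the trace and determinant of $A_{f-1}(0)\cdots A_0(0)$.

The cokernel of $A_i$ on $C[[u]]^2$ is projective of rank $e$ over $C$. Let $\lambda_i$ be its determinant and $\lambda=\bigotimes_i\lambda_i$. For regular $\gamma$, using the lattice $C[[u]]\oplus uC[[u]]$ instead changes $\lambda_i$ by the line bundle of $y_i$, so it gives the same $\lambda$.
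\end{Pt}

\begin{Def}\label{defS}
Let $Y=\coprod_\gamma Y^\gamma$ and $\cS=\vartheta_*(\lambda\otimes L^*\cM)$, a coherent sheaf of $\cH$-modules on $\cX$. If $\rb$ is not tr\`es ramifi\'e, $\cS(\rb)$ is the fibre of $\cS$ at $\rb$. If $\rb$ is tr\`es ramifi\'e, with $\eta$ as in (G4), $\cS(\rb)$ is the character $(\mathrm{St}\otimes\eta)^{I^{(1)}}$.
\end{Def}

\subsection{A mod $p$ Langlands correspondence in families}

\begin{Pt}\label{global}
Let $\bF$ be totally real of even degree, and $D/\bF$ the totally definite quaternion algebra split at all finite places. Let $\bar r:G_\bF\to GL_2(k)$ be modular. The \emph{Taylor--Wiles hypothesis}, assumed from now on, is that $\bar r|_{G_{\bF(\mu_p)}}$ is irreducible and that, if $p=5$, its projective image is not $PSL_2(\mathbb F_5)$. Let $\zeta$ be the Teichm\"uller lift of $\omega^{-1}\det\bar r$. For each finite place $v$, let $R_v$ be the ring of framed lifts of $\bar r_v$ with determinant $\varepsilon\zeta$.

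Let $\Sigma$ be a finite set of finite places prime to $p$. We require it to contain those where $\bar r$ ramifies, and one place $w_0$ with $R_{w_0}$ formally smooth; such places exist by \cite[Lem.~4.11]{DDT}. Put $G_p=\prod_{v|p}GL_2(\bF_v)$ and $G_\Sigma=\prod_{w\in\Sigma}GL_2(\bF_w)$. Consider the smooth $k$-valued functions on $D^\times\backslash(D\otimes\mathbb A_f)^\times$ with central character $\zeta$ that are spherical outside $p$ and $\Sigma$. Let $\pi(\bar r)$ be the subspace on which each spherical operator $T_w$ acts by the trace of $(\bar r\otimes\omega^{-1})(\mathrm{Frob}_w)$. It is a representation of $G_p\times G_\Sigma$.
\end{Pt}

\begin{Pt}\label{whit}
Let $w\in\Sigma$, with uniformizer $\varpi_w$, and let $\psi:\bF_w\to\cO^\times$ have conductor $o_w$. Fix $n\geq1$ such that $\zeta$ is trivial on $1+\varpi_w^no_w$. Let $\be_w$ be the idempotent of the character $\mat ab01\mapsto\psi(b)$ of the compact group where $a\in1+\varpi_w^no_w$ and $b\in\varpi_w^{-n}o_w$. This group has pro-order prime to $p$.

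For a smooth module $N$, the image $\be_wN$ maps isomorphically onto the Whittaker coinvariants. To see this, view $N$ as a sheaf on the dual of the unipotent radical; the elements $a$ act simply transitively on the relevant neighbourhood of $\psi$. In particular $\be_wN=0$ if and only if $SL_2(\bF_w)$ acts trivially on $N$.

Let $\fZ_w$ be the center of the block of smooth $\cO[GL_2(\bF_w)]$-modules attached to $\bar r_w$. By \cite{He}, the functor $\be_w$ on this block is represented by a projective object $W_w$, admissible over $\fZ_w$, with $\be_wW_w=\fZ_w$. By \cite{HM}, there is a map $\fZ_w\to R_w$ interpolating the classical correspondence. Let $\Pi_w$ be the quotient of $W_w\otimes_{\fZ_w}R_w$ by its $SL_2(\bF_w)$-invariants. This is the family of Emerton and Helm \cite{EH}. It has no $SL_2(\bF_w)$-invariants, as this group is perfect. Put $\pi_w=(\Pi_w\otimes_{R_w}k)^\vee$, which depends only on $\bar r_w$.
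\end{Pt}

\begin{Th}\label{main}
There is an admissible smooth representation $\pi_p$ of $G_p$ such that
\begin{itemize}
\item[(i)] $\pi_p^{I^{(1)}}\cong\bigotimes_{v|p}\cS(\bar r_v)^\vee$ as modules over $\bigotimes_{v|p}\cH_v$;
\item[(ii)] $\pi(\bar r)\cong\pi_p\otimes\bigotimes_{w\in\Sigma}\pi_w$ as representations of $G_p\times G_\Sigma$.
\end{itemize}
\end{Th}

\begin{Cor}
For any compact open subgroups $K_w\subset GL_2(\bF_w)$, the Hecke module of $\bar r$-eigenforms of level $I^{(1)}\prod_{w\in\Sigma}K_w$ is the direct sum of $\prod_w\dim\pi_w^{K_w}$ copies of $\bigotimes_{v|p}\cS(\bar r_v)^\vee$.
\end{Cor}

\begin{Pt}\label{versal}
We start the proof by making $\cS(\rb)$ concrete. Fix $F$ and $\rb$, let $\zeta$ be the Teichm\"uller lift of $\omega^{-1}\det\rb$, and let $R$ be the framed lifting ring with determinant $\varepsilon\zeta$. Let $R^\gamma$ be its quotient of type $\gamma$ and $\cY^\gamma\to\Spec R^\gamma$ the projective morphism given by $\vartheta$. As $p$ is odd, unramified twisting shows that letting the determinant vary only adds a power series variable. We may therefore transfer to $\cY^\gamma$ the properties of $Y^\gamma$ that are smooth-local on $\cX^\gamma$. In particular all its geometric fibres in characteristic $p$ are Kisin schemes. Put
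$$A^\gamma=\Gamma(\cY^\gamma,\cO),\qquad\Lambda^\gamma=\Gamma(\cY^\gamma,\lambda).$$
If $\rb$ is not tr\`es ramifi\'e, flat base change gives
\begin{equation}\label{fibre}
\cS(\rb)=\textstyle\bigoplus_\gamma\cM^\gamma\otimes_{Z^\gamma}(\Lambda^\gamma\otimes_Rk).
\end{equation}
When $\vartheta^{-1}(\rb)$ is finite this is $\cM\otimes_Z\cO_{\vartheta^{-1}(\rb)}$, a formula of the same shape as the one in \cite{PS1}.

The next three subsections characterize $\Lambda^\gamma$, and a Steinberg analogue, by self-duality. The last two apply this to patched modules.
\end{Pt}

\subsection{The morphism $\vartheta$ in the potentially crystalline case}

In this subsection we write $\cY,A,\Lambda$ for $\cY^\gamma,A^\gamma,\Lambda^\gamma$. By (G2) and (G3), $\cY\to\Spec R^\gamma$ is an isomorphism outside a closed subset of codimension at least two in the target.

For regular $\gamma$ and $J=(j_i)\in\{0,1\}^{\bbZ/f}$, let $Y(J)$ be the locus in the special fibre of $Y^\gamma$ where $y_i=0$ if $j_i=0$, and $x_i=0$ if $j_i=1$. Write $s_i$ for the other one of $x_i,y_i$, and $|J|=\sum j_i$. Define $\cY(J)$ in the same way. For non-regular $\gamma$ there is a single label $J$, and $Y(J)$ is the whole special fibre.

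\begin{Lem}\label{local}
The scheme $\cY$ is a normal, $\cO$-flat local complete intersection with reduced special fibre. Each $Y(J)$ is irreducible and each $\cY(J)$ is normal. At a generic point of the locus in $\cY(J)$ where $s_i=0$ for all $i$ in a given set, $\cY$ is smooth over the product of the corresponding $\{x_iy_i=p\}$, after rescaling $y_i$ by a unit.
\end{Lem}

\begin{proof}
Trivialize the source and the target of Frobenius modulo $uE_i$. This shows that $Y^\gamma$ is smoothly equivalent to the product of the truncations of the $X_i$ modulo $uE_i\fI$. Each truncation is cut out by $e$ equations in an open subset of an affine space. Its special fibre is open in $Q_e\times\bbA^4$ in the non-regular case, and in $Q'_e\times\bbA^4$ in the regular case, where
$$Q_n=\{ad\equiv bc\bmod u^n\},\qquad Q'_n=\{ad\equiv ubc\bmod u^n\}\qquad\text{in }\bbA^{4n}.$$
The part of $Q_n$ where one of $a,b,c,d$ is a unit is smooth and irreducible of dimension $3n$. Its complement is $Q_{n-2}\times\bbA^4$, or a point if $n=1$. By induction $Q_n$ is an irreducible normal complete intersection.

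The scheme $Q'_e$ is the union of $\{a(0)=0\}$ and $\{d(0)=0\}$, both isomorphic to $Q_{e-1}\times\bbA^3$. It is smooth where $a$ or $d$ is a unit. The two components meet in $Q'_{e-1}\times\bbA^2$, with the roles of $a,d$ and $b,c$ exchanged. So $b$ or $c$ is a unit at each generic point of the intersection. There one can solve the determinant equation for the other of the two, and the only remaining relation is the one between $x_i,y_i$ and $p$. The lemma follows, using (G2) for normality.
\end{proof}

\begin{Prop}\label{canonical}
The dualizing sheaf of $\cY$ is isomorphic to $\lambda^{2}$.
\end{Prop}

\begin{proof}
The quotient $N_i=\cI\backslash X_i$ is the completion of the projective local model of Pappas and Rapoport, which is normal by the preceding proof. Its generic fibre is a form of $(\bbP^1)^e$, parametrizing $\ker(A_i\bmod E_i)\cong\coker A_i$. There we have an isomorphism
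$$\omega_{N_i}\cong\lambda_i^2\otimes\det\nolimits_\cO\big((\cO[u]/E_i)^2\big)^{-1},$$
equivariant for right multiplication by $\cI$. Its divisor on $N_i$ is vertical, so it is $c\dv(x_i)+c'\dv(p)$, with no first term in the non-regular case. The integer $c$ does not depend on $i$, since the $N_i$ are conjugate under the Frobenius of $\cO$.

Now work modulo $p^n$, and let $\mathcal K=1+u^N\fI$ with $N$ large. Twisted conjugation and left multiplication by $\mathcal K^f$ are free actions on $\prod X_i$ with the same orbits \cite[\S2]{PR}. So $\prod\mathcal K\backslash X_i$ is an $(\cI/\mathcal K)^f$-torsor both over $Y^\gamma$ and over $\prod N_i$. Both relative tangent bundles are given by the adjoint representation. Hence $\omega_{Y^\gamma}$ is the pull-back of $\boxtimes\,\omega_{N_i}$ under $Y^\gamma\to\prod[N_i/\cI]$.

The terms $c\dv(x_i)$ cancel in the product, by \ref{Llambda}. The determinant terms depend only on the top exterior power of the Breuil--Kisin module. This is the unique lattice of its Hodge type in a rank one \'etale $\varphi$-module, so it comes from the base. Passing to a smooth chart of $\cX^\gamma$ also changes the dualizing sheaf only by a line bundle from the base. Thus $\omega_\cY\otimes\lambda^{-2}$ is trivial modulo every $p^n$. The $p$-power torsion in its $H^1$ is bounded, so some trivialization modulo $p$ lifts to $\cY$.
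\end{proof}

Stratifications of Kisin varieties like the following one were used by Imai \cite{Im}.

\begin{Prop}\label{paving}
The reduced closed fibre of $\cY\to\Spec R$ is paved by affine spaces.
\end{Prop}

\begin{proof}
Let $\Phi_i$ be Frobenius matrices of the \'etale $\varphi$-module. The fibre consists of the cosets $(g_i\cI)$ with $g_i^{-1}\Phi_i\varphi(g_{i-1})T_i^{-1}\in X_i$. We use strata of the form $g_i=h_iw_i$, where $w_i$ is a fixed monomial matrix and $h_i$ runs through a subgroup of a root group, with entry $\xi_i$. The determinant condition depends only on the $w_i$. The remaining conditions bound below the valuations of the entries of $h_i^{-1}\Phi_i\varphi(h_{i-1})$. Since $\varphi$ is $k$-linear, it suffices to see that each entry is affine-linear in $\xi_i,\varphi(\xi_{i-1})$, or has constant valuation.

If the $\varphi$-module is reducible, take the $\Phi_i$ upper triangular and use the orbits of the upper unipotent group. All the entries are then affine-linear.

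Otherwise it is induced from the unramified quadratic extension, and we can take the $\Phi_i$ monomial, with monomial entries. They act on the standard apartment $\mathbb R$ of the tree by maps $o\mapsto\pm po+\text{integer}$, and there is a unique fixed tuple $(o_i)$. If one $o_i$ were an integer, all would be. We could then make $\Phi_i\in u^{\bbZ}GL_2(k)$, contradicting irreducibility. So the stabilizers $\cI_i$ of the $o_i$ are Iwahori subgroups, and $\Phi_i\varphi(\cI_{i-1})\Phi_i^{-1}\subset\cI_i$.

Use the orbits of $\prod\cI_i$. Each $\cI_i$-orbit is homogeneous under the intersection of $\cI_i$ with one of the two root groups. If $h_i$ and $h'_i=\Phi_i\varphi(h_{i-1})\Phi_i^{-1}$ lie in the same root group, the entries of $h_i^{-1}h_i'$ are affine-linear. If not, the only non-linear entry is $1-\xi_i\xi_i'$, where $\xi'_i$ is the entry of $h'_i$. This is a unit, because $h_i,h_i'\in\cI_i$.
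\end{proof}

\begin{Pt}\label{lines}
We now examine the components contracted by $\vartheta$. Call $i$ \emph{critical} for $J$ if $j_{i-1}\ne j_i$ and $n_i=(p-1)j_i$; compare the set $\mathcal P_\tau$ of \cite{CEGS2}. Let $m(J)$ be the number of critical indices, with $m(J)=0$ for non-regular $\gamma$.

Let $\gamma$ be regular and $\kappa\supset k$ an algebraically closed field. Put $\Omega=\mat01u0$, $P_1=GL_2(\kappa[[u]])$ and $P_0=\Omega P_1\Omega^{-1}$. The condition $y_i=0$ says that $A_i\in\diag(1,u)M_2(\kappa[[u]])$, and the condition $x_i=0$ is its conjugate by $\Omega$. So the $i$-th condition defining $Y(J)$ is stable under $P_{j_i}$ on the left and $P_{1-j_i}$ on the right. If $i$ is critical, $\phi_i$ preserves $P_{j_{i-1}}=P_{1-j_i}$ and induces the identity on its quotient $GL_2(\kappa)$.

Let $g_{i-1}$ run through $P_{j_{i-1}}/\cI=\bbP^1$ for each critical $i$. This gives, through every $\kappa$-point of $\cY(J)$, a copy of $(\bbP^1)^{m(J)}$ contained in $\cY(J)$ and in the Kisin scheme. On the line attached to $i$:
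\begin{itemize}
\item $s_{i-1}$ and $s_i$ are linear forms, and the other $s_l$ are constant;
\item $\lambda$ is trivial, as one sees by computing it with the lattice fixed by $P_{j_{i-1}}$, cf.\ \ref{Llambda}.
\end{itemize}
\end{Pt}

\begin{Lem}\label{tangent}
If $m(J)\le1$, the Kisin scheme is smooth of dimension $m(J)$ at the generic points of $\cY(J)$.
\end{Lem}

\begin{proof}
For non-regular $\gamma$ this follows from (G3) and the irreducibility of $Y(J)$. Let $\gamma$ be regular. By \ref{lines} and semicontinuity, it suffices to find one point of $Y(J)$ where the Kisin scheme has tangent space of dimension at most $m(J)$.

Put $r_i=n_i$ if $j_i=0$ and $r_i=p-1-n_i$ if $j_i=1$. Put $\theta_i=u$ if $r_i=0$ and $\theta_i=1$ otherwise. Take the point with $\Omega^{j_i}A_i\Omega^{-j_i}=\mat1{\theta_i}0{u^e}$. A tangent vector is a tuple $\xi_i\in M_2(k((u)))/\fI$ such that
$$\xi_iA_i-A_i\phi_i(\xi_{i-1})\in\fI,\qquad\tr\xi_i-\varphi(\tr\xi_{i-1})\in k[[u]].$$
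The second condition makes the traces integral, so we may take them to be zero. Write the conjugates of $\xi_i$ and $\phi_i(\xi_{i-1})$ by $\Omega^{j_i}$ as $\mat{h_i}{b_i}{uc_i}{-h_i}$ and $\mat{h'}{b'}{uc'}{-h'}$. Then
$$h'=\pm\varphi(h_{i-1}),\qquad b'=u^{r_i}\varphi(b^*),\qquad c'=u^{p-1-r_i}\varphi(c^*),$$
where $(b^*,c^*)$ is $(b_{i-1},c_{i-1})$ if $j_{i-1}=j_i$, and $(c_{i-1},b_{i-1})$ otherwise. The first condition implies, modulo $k[[u]]$,
$$u^eb_i\equiv b'-2\theta_ih'-u\theta_i^2c',\qquad c_i\equiv u^ec'.$$
As $p$ is odd, the three terms $b'$, $\theta_ih'$, $u\theta_i^2c'$ have exponents in distinct classes modulo $p$. So each has pole order at most $\max(0,N_i-e)$, where $N_i$ is the pole order of $b_i$. One of them is $u^s\varphi(b_{i-1})$, with $s=p+2$ if $i$ is critical and $s\le p-1$ otherwise.

Suppose that $N=\max N_i\ge2$ and $N_{i-1}=N$. Then $pN-s\le\max(0,N_i-e)\le N-1$. This forces $p=3$, $N=N_i=2$, and $i$ critical. Repeating the argument, every index is critical. This is impossible, since $m(J)\le1$ and a critical index requires $f\ge2$.

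Hence $N\le1$, and the three terms are integral. So $h_{i-1}$ and $b^*$ are integral, and so is $c^*$, except for a possible simple pole when $r_i=0$. Then $c'$ has at most a simple pole, and every $c_i$ is integral. All that remains is a simple pole of $b_{i-1}$ for critical $i$.
\end{proof}

\begin{Prop}\label{codim2}
The module $\Lambda$ is reflexive over the normal ring $A$. Let $\fp\subset A$ be a prime of height two containing $p$. Then $A_\fp$ is a complete intersection and $\Lambda_\fp$ is free. Moreover, either $A_\fp/p$ is regular, or $\gamma$ is regular and there is $c\geq 0$ such that $x/p^c\in A_\fp$ and $A_\fp/(p,x/p^c)$ is a discrete valuation ring.
\end{Prop}

\begin{proof}
For reflexivity, let $\sigma$ be a rational section of $\lambda$ with poles only on contracted components of the special fibre. Suppose that its least order $n$ along a component is negative. Among the components with order $n$, choose $\cD\subset\cY(J)$ with $|J|$ maximal. By \ref{tangent}, $J$ has a critical index. The section $p^{-n}\sigma$ is regular on $\cY$. It vanishes nowhere on the corresponding line through a generic point of $\cD$, since $\lambda$ is trivial there. But this line meets a component with label of size $|J|+1$, and $p^{-n}\sigma$ vanishes on that component. This contradiction shows that $\sigma\in\Lambda$.

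If the fibre over $\fp$ is finite, $A_\fp$ is a local ring of $\cY$, and the remaining claims follow from \ref{local}. Otherwise, base change to the strict henselization $A^\sharp$ of $A_\fp$. We obtain a regular surface $\cY^\sharp$, whose special fibre is connected and reduced with normal crossings.

By \ref{lines} and \ref{tangent}, each contracted curve has $m(J)=1$ and is one of the lines of \ref{lines}. So it meets the rest of the special fibre in exactly two rational points, on components with labels of sizes $|J|-1$ and $|J|+1$. Each component that is not contracted is local. The special fibre is therefore a chain $C_0,\dots,C_n$, whose interior members are the contracted curves, and $x$ has order $c+j$ along $C_j$ for some $c$.

The functions $x'=x/p^c$ and $y'=p^n/x'$ lie in $A_\fp$. They restrict to uniformizers on $C_0$ and $C_n$ respectively, and to zero on the opposite end. The ring $A^\sharp/p$ embeds in the ring of pairs of functions on $C_0$ and $C_n$ that agree at the closed points. The maximal ideal of that ring is generated by $x',y'$, so the two rings are equal by Nakayama's lemma. Hence $A_\fp$ has embedding dimension at most three, and $A_\fp/(p,x')$ is a discrete valuation ring.

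Finally, $\lambda$ is trivial on the chain and has no $H^1$ there. So $H^1(\cY^\sharp,\lambda)=0$, and a trivialization lifts to $\cY^\sharp$.
\end{proof}

\subsection{The semistable case}

\begin{Pt}
Keep the notation of \ref{versal} and put $d=[F:\Qp]$. Let $\eta:F^\times\to k^\times$ satisfy $\eta^2=\omega^{-1}\det\rb$. Twisting by its Teichm\"uller lift, we assume $\eta=\zeta=1$. The $G_F$-stable lines $\ell$ on which inertia acts by $\varepsilon$ form a closed subscheme of $\bbP^1_R$, defined by forms of degree at most two; compare \cite{Sn}. The action on $\ell$ is $\varepsilon\mu$ with $\mu$ unramified. Put $\alpha=\mu(\varpi)$.

Let $\cY^\eta$ be the open and closed part at whose closed points $\alpha=1$. Let $Z$ map to $A^\eta=\Gamma(\cY^\eta,\cO)$ through the trivial orbit, by $z=1$ and $t=\alpha+q\alpha^{-1}$. Then $\delta$ is a unit times $\alpha-1$. The image $R^\eta$ of $R\otimes Z$ contains $\alpha$, by Hensel's lemma.
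\end{Pt}

\begin{Prop}\label{steinberg}
Suppose that $\cY^\eta$ is not empty.
\begin{itemize}
\item[(i)] It has relative dimension $d+3$ and is locally smooth over $\cO[\delta,\beta]/(\delta\beta)$.
\item[(ii)] The map $\cY^\eta\to\Spec R^\eta$ is an isomorphism, except over the closed point when $\rb$ is scalar.
\item[(iii)] There is a line bundle $\lambda$ with $\lambda^2\cong\omega_{\cY^\eta}$. Both $A^\eta$ and $\Lambda^\eta:=\Gamma(\cY^\eta,\lambda)$ satisfy Serre's condition $S_2$.
\item[(iv)] If $\rb$ is tr\`es ramifi\'e, $\Lambda^\eta\otimes_Rk$ has dimension one. Otherwise $\Lambda^\eta[\delta]\subset\fm_R\Lambda^\eta$.
\end{itemize}
\end{Prop}

\begin{proof}
(i) Given $\ell$ and $\mu$ over an Artinian ring $C$, a lift is a cocycle with values in $C(\varepsilon\mu^2)$. Over $\cO[[\delta]]$, Galois cohomology is computed by a perfect complex, and $H^2=\cO[[\delta]]/\delta$ by local duality. So the cocycles are the solutions in $C^{d+2}$ of one equation $\delta\beta=0$, where $\beta$ is a coordinate. Restriction to inertia, followed by Kummer theory and the valuation, is a linear form on cocycles that is killed by $\delta$ and is non-zero for $C=k$. It is therefore a unit times $\beta$.

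(ii) The fibre over $(\rho,\alpha)$ is the projective space of $\Hom_{G_F}(\varepsilon\mu,\rho)$. It is a reduced point unless $\rho$ is scalar, and this can happen only at the closed point.

(iii) If $\rb$ is not scalar, take $\lambda$ trivial. If it is scalar, the closed fibre is $\bbP^1_k$. Line bundles on $\cY^\eta$ are then determined by their degree, since the graded pieces of the $\fm_R$-adic filtration of the structure sheaf are globally generated and so have no $H^1$. The normal bundle of $\bbP^1_k$ in the regular branch $\beta=0$ is built from two trivial bundles, for $p$ and $\delta$, and $d+1$ copies of $\Hom(\rb/\ell,\ell)=\cO(-2)$. The two branches meet in the principal divisor $\delta=0$ of this one. By adjunction $\omega_{\cY^\eta}$ has degree $2d$, and we take $\lambda=\cO(d)$. The condition $S_2$ holds because $\cY^\eta$ is Cohen--Macaulay and $\bbP^1_k$ has codimension at least two.

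(iv) The map from $\Lambda^\eta\otimes_Rk$ to the sections of $\lambda$ on the scheme-theoretic closed fibre is bijective. This is clear if $\rb$ is not scalar. If it is scalar, the ideal $\mathcal J$ of $\cY^\eta$ in $\bbP^1_R$ is generated in degree two, so $H^1(\mathcal J(d))=0$ and $\Lambda^\eta$ is generated by the $d+1$ monomials.

If $\omega\ne1$ or $\rb$ is ramified, the closed fibre is a reduced point, and $\beta$ is non-zero there exactly when $\rb$ is tr\`es ramifi\'e. In the remaining case the cocycle is trivial on inertia, so $\beta$ vanishes on the closed fibre. As sections killed by $\delta$ are locally multiples of $\beta$, the claim follows.
\end{proof}

\subsection{A purity theorem}

Take finitely many triples $(\cY_v,A_v,\Lambda_v)$, each attached to some field, some $\rb$, and some orbit $\gamma$ or character $\eta$. Let $B$ be a complete local $\cO$-flat complete intersection with an $\cO$-point. Put $A_0=\widehat\bigotimes_vA_v$ and $A=A_0\hot B$, the products being taken over $\cO$. These rings satisfy $S_2$.

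\begin{Th}\label{purity}
Let $V\subset\Spec A$ be an open subset containing all primes of height at most two. Then every $\mu_2$-torsor $P$ on $V$ is trivial.
\end{Th}

\begin{proof}
1. \emph{The case $B=\cO$.} Let $\cY\to\Spec A_0$ be the product of the $\cY_v$. The labels $J$ and the number $m(J)$ now involve the indices of all the regular factors. By \ref{paving} and proper base change, $H^1(\cY,\mu_2)=0$. Since $\Gamma(\cY,\cO)=A_0$, it suffices to extend the pull-back of $P$ to $\cY$.

On each irreducible component of $\cY$, the torsor is generically given by the square root of a function $g$. For a component $\cD\subset\cY(J)$ of the special fibre, let $r(\cD)\in\bbZ/2$ be the order of $g$ along $\cD$. We show that $r(\cD)=0$, by induction on
$$h(J)=\#\{i:n_i=(p-1)j_i\}.$$
If $m(J)\le1$, the generic point of $\cD$ maps into $V$ by \ref{tangent}, so $r(\cD)=0$.

Otherwise choose two critical indices $i\neq i'$. On the corresponding $\bbP^1\times\bbP^1\subset\cD$, the forms $s_i$ and $s_{i'}$ have bidegrees $(1,*)$ and $(*,1)$, so they have a common zero. Localize at a generic point of $\cD\cap\{s_i=s_{i'}=0\}$. By \ref{local}, the singularity there is $xy=x'y'=p$. Four components of the special fibre pass through it: $\cD$, and three whose labels are obtained by changing $j_i$, $j_{i'}$ or both. These three labels have smaller $h$.

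Blowing up $(x,x')$ gives a regular scheme and replaces the point by a line. Each of the four components has degree $\pm1$ on this line, and $\dv(g)$ has degree zero. The horizontal part of $\dv(g)$ is even. So the four values of $r$ sum to zero, and $r(\cD)=0$ by induction.

Thus $P$ extends over all points of codimension one in $\cY$. It is already defined at the points of codimension two in characteristic zero. All the other local rings are pure, so $P$ extends to $\cY$ \cite[X.3.3, X.3.4]{SGA2}. Indeed, those of dimension at least three are complete intersections. Those of dimension two are regular, or smooth over $\cO[\delta,\beta]/(\delta\beta)$. In the last case the punctured strict henselization is the union of two simply connected schemes meeting in one point.

\smallskip
2. \emph{The general case.} We may assume that $A$ is local. Let $V_0\subset\Spec A_0$ be the complete intersection locus. It contains all primes of height at most two, by \ref{codim2} and \ref{steinberg}. Its preimage in $\Spec A$ is a local complete intersection, so by purity we may assume that $V$ is this preimage. Restricting along the $\cO$-point of $B$ and applying the first case, we see that $P$ is trivial on the fibre $V_0\otimes k$ over the closed point of $B$.

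Suppose that $P$ is not trivial. Then $\tilde A=\Gamma(P,\cO)$ is a finite local $A$-algebra satisfying $S_2$, so its spectrum is connected in codimension one. By Grothendieck's connectedness theorem \cite[XIII.2.1]{SGA2}, the same is true of its quotient by a system of parameters of $B$. The complement of $V_0\otimes k$ in $\Spec(A_0\otimes k)$ has codimension at least two. Hence $P$ is connected over $V_0\otimes k$, a contradiction.
\end{proof}

\begin{Cor}\label{rigid}
Let $M$ be an MCM $A$-module that is invertible at all primes of height at most two and is isomorphic to $\Hom_A(M,\omega_A)$. Then $M\cong(\widehat\bigotimes_v\Lambda_v)\hot B$.
\end{Cor}

\begin{proof}
Call the right-hand side $\Lambda$. By \ref{codim2} and \ref{steinberg}, it satisfies $S_2$ and is invertible in codimension two. Let $V$ be the open set where both modules are invertible. On $V$ we have $M^2\cong\omega_A$. We also have $\Lambda^2\cong\omega_A$: this holds outside codimension two by \ref{canonical} and \ref{steinberg}, and it extends by $S_2$. So $M\otimes\Lambda^{-1}$ comes from a $\mu_2$-torsor on $V$, and is trivial by \ref{purity}. Taking sections over $V$ gives $M\cong\Lambda$.
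\end{proof}

\subsection{Patched modules in codimension two}

\begin{Pt}\label{patch}
We return to the setting of \ref{global}. For $w\in\Sigma$, the ring $R_w$ is a reduced flat complete intersection of relative dimension three \cite[Thm.~2.5]{Sh}. A minimally ramified lift gives it an $\cO$-point \cite[\S2.4.4]{CHT}. Put
$$R_\Sigma=\widehat{\textstyle\bigotimes}_{w\in\Sigma}R_w,\qquad B=R_\Sigma[[t_1,\dots,t_g]],\qquad R_\infty=\big(\widehat{\textstyle\bigotimes}_{v|p}R_v\big)\hot B.$$
We apply the Taylor--Wiles--Kisin construction at all levels at once, over a finite residue field, and extend scalars to $\cO$; see \cite[\S6]{EGS} and \cite[\S4]{Ma}. For a suitable $g$, it gives a power series ring $S_\infty$ over $\cO$, of dimension $\dim B+\sum_{v|p}(3+[\bF_v:\Qp])$, with a map to $R_\infty$. For each open subgroup $K_p\subset I^{(1)}$, it gives an admissible smooth $R_\infty[G_\Sigma]$-module $\bM(K_p)$ with a commuting Hecke action, such that
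$$\bM(K_p)\otimes_{R_\infty}k=\big(\pi(\bar r)^{K_p}\big)^\vee .$$

Let $\nu=(\nu_v)_{v|p}$, where each $\nu_v$ is an orbit $\gamma$ or a character $\eta$. We define a direct summand $\bM^\nu$ of $\bM(I^{(1)})$. If $\nu_v=\gamma$, apply $\be_\gamma$. If $\nu_v=\eta$, twisted to be trivial, apply $\be_-$ and take the part where $t-1$ is topologically nilpotent. Put $\be=\prod_{w\in\Sigma}\be_w$, $M^\nu=\be\bM^\nu$ and $A=(\widehat\bigotimes_vA^{\nu_v})\hot B$. We use five properties.

\smallskip
(P1) \emph{Exactness.} Fix a small level at $w_0$, and let $K$ be the product of the groups $GL_2(o_v)$ at the other places of $\Sigma$ and above $p$. For a smooth representation $\sigma$ of $K$, finite over $\cO$ and with central character $\zeta^{-1}$, tensor the patched module with $\sigma$ and take $K$-coinvariants. This functor is exact. Its value is finite free over $S_\infty$ if $\sigma$ is a lattice, and over $S_\infty/p$ if $p\sigma=0$. For a lattice $\sigma$, we call its value on the dual lattice the \emph{$\sigma$-part}.

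(P2) \emph{Duality.} The module $\bM(K_p)$ is isomorphic to its smooth $S_\infty$-dual, formed with $\iota$. This comes from the standard pairing on forms, twisted by $\zeta$ and by the Atkin--Lehner elements at the Taylor--Wiles primes \cite[\S4]{Ma}. Now $\be_w^\iota$ acts as the conjugate of $\be_w$ by $\diag(-1,1)$, and $U$ exchanges $\chi$ and $\chi^s$. So $M^\nu\cong\Hom_{S_\infty}(M^\nu,S_\infty)$.

(P3) \emph{Local-global compatibility.} The center $\fZ_w$ acts through $R_w$. The part given by a type at $w$ is a module over the corresponding quotient of $R_w$. The ring $R_v\otimes Z_v$ acts on $\bM^\nu$ through its image in $A^{\nu_v}$. All this is checked on classical eigenforms at each finite level. The image agrees with $A^{\nu_v}$ outside codimension two and the modules are MCM, so the action extends uniquely to $A$.

(P4) \emph{Rank one.} Choose a geometric component of each local lifting ring, potentially semistable of weight two above $p$. Then there is a modular lift of $\bar r$, unramified outside $p$ and $\Sigma$, on these components. This is the Khare--Wintenberger method combined with modularity lifting in weight two; see \cite[\S3]{Ge}, \cite[Thm.~3.2.2]{BD} and its proof, and also \cite{GK,EGPZ}. Such a lift is a regular point, so the rank can be read off there from multiplicity one. Thus $M^\nu$ has rank one on every component of $\Spec A$. It is finite and MCM, being an increasing union of MCM direct summands of rank at most one. The same holds, on the components of the given type, if some $\be_w$ are replaced by types.

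(P5) \emph{Ihara's lemma.} By strong approximation, a form fixed by some $SL_2(\bF_v)$ factors through the reduced norm. So $\pi(\bar r)$ has no non-zero vector of this kind. Nakayama's lemma and (P2) give two consequences.
\begin{itemize}
\item For $w\in\Sigma$, the module $\bM(K_p)$ is generated under $GL_2(\bF_w)$ by the image of $\be_w$, and has no $SL_2(\bF_w)$-invariants.
\item At Iwahori level at a place $v$ of $K$, define $\mathsf a,\mathsf b,\delta$ as in \ref{hecke}, inverting $q_v+1$ if necessary. Then $\mathsf b$ is surjective, and $\mathsf a$ is injective with MCM cokernel. This holds with any lattices at the other places. In particular, for the $\be_-$-part $N$, both $N/\delta N=\coker\mathsf a$ and $N[\delta]=\ker\mathsf b$ are MCM.
\end{itemize}
\end{Pt}

\begin{Prop}\label{invertible}
The module $M^\nu$ is invertible at every prime $\fp\subset A$ of height at most two.
\end{Prop}

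\begin{proof}
The ring $A$ is reduced, so by (P4) it suffices to show that $M^\nu_\fp$ is cyclic. We may extend scalars to $\cO'=\cO[\xi+\xi^{-1}]$, where $\xi$ is a primitive $p$-th root of unity. This ring has uniformizer $\varpi'=(\xi-\xi^{-1})^2/4$. Let $\kappa$ be an algebraic closure of the residue field of $\fp$, and $\rho_w$ the representation over $\kappa$ at $w\in\Sigma$.

\smallskip
1. \emph{Replacing Whittaker vectors by types.} The module $W_w\otimes_{\fZ_w}\kappa$ has a unique generic constituent $\tau_w$, which is a quotient. Let $\bN$ be the module defined like $M^\nu$ but without applying $\be_w$. By (P3) and (P5), there is a surjection
$$(W_w\otimes\kappa)\otimes_\kappa(\be_w\bN\otimes_A\kappa)\longrightarrow\bN\otimes_A\kappa$$
whose kernel is killed by $\be_w$. So $\bN\otimes_A\kappa$ surjects onto $\tau_w\otimes(\be_w\bN\otimes_A\kappa)$. Suppose that $\sigma$ is a lattice for $GL_2(o_w)$ with $\Hom(\tau_w,\sigma\otimes\kappa)\ne0$. By right exactness, replacing $\be_w$ by the $\sigma$-part does not lower the dimension of the fibre at $\fp$. This can be repeated at several places.

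We do so at every $w$ for which $R_w$ is not smooth over $\cO$ at $\rho_w$. For such a $w$ there is a non-zero map $\rho_w\to\rho_w\otimes\varepsilon$ of trace zero. Also $\rho_w$ is not scalar: a scalar point of this kind would be the closed point of $R_w$, which has height four. The map is invertible or nilpotent, which leaves three cases. For the description of $\tau_w$ in each, see \cite{V89}.

(a) Either $\varepsilon=1$ in $\kappa$ and $\rho_w$ is a sum of two distinct characters, or $\varepsilon$ has order two and $\rho_w$ is irreducible and induced from the unramified quadratic extension. Inertia has finite image of order prime to $p$. Let $\sigma$ be the type of its Teichm\"uller lift. Then $\tau_w$ is an irreducible principal series, or is compactly induced from $\sigma\otimes\kappa$. In both cases it has $\sigma\otimes\kappa$ as a direct summand. The lifts with this restriction to inertia form a smooth scheme.

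(b) One has $\rho_w^{\rm ss}=\chi\oplus\chi\varepsilon$ and $q_w=-1$ in $\kappa$. After twisting, $\chi$ is unramified. Let $\sigma$ be a lattice in the cuspidal type for which a generator of tame inertia has eigenvalues $\xi^{\pm1}$. Then $\tau_w$ is compactly induced from $\sigma\otimes\kappa$. In a lift of this type, Frobenius has trace zero. It anticommutes with the trace-free part of the generator, whose square is $\varpi'$. Diagonalizing Frobenius, we see that these lifts form a scheme smooth over $\cO'[\beta_1,\beta_2]/(\beta_1\beta_2-\varpi')$, hence regular.

(c) One has $\rho_w^{\rm ss}=\chi\oplus\chi\varepsilon$ and $q_w\neq-1$ in $\kappa$. After twisting, $\tau_w$ is the Steinberg representation, and we take the $\be_-$-part at Iwahori level. Near $\rho_w$ it is supported on the unramified branch and the Steinberg branch. Both are smooth there; for the second, argue as in \ref{steinberg} (i) and (ii) with $\mu=1$, using that $\rho_w$ is not scalar. If both branches contain $\rho_w$, call $w$ \emph{nodal}. In characteristic zero their union is $\delta\beta=0$, with $\beta$ the monodromy.

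Similarly, call $v|p$ nodal if $\nu_v$ is a character and $\delta,\beta$ vanish at $\fp$.

\smallskip
2. \emph{Cyclicity.} Let $N$ be the resulting module and $C$ the completed tensor product of the resulting rings, both localized at $\fp$. Then $N$ is MCM of rank one over $C$, and $\dim C\le2$. Near $\fp$, each factor now has generically reduced special fibre. So if $p\in\fp$, at most one factor is not smooth over $\cO'$ at $\fp$. If $p\notin\fp$, only nodal factors are singular, and there are at most two. This leaves four possibilities.

\emph{The ring $C$ is regular.} Then $N$ is free by the Auslander--Buchsbaum formula.

\emph{There is one nodal factor.} By (P5), $N/\delta N$ is MCM of rank one over the Steinberg branch of $C$, which is regular. So $N/\delta N$ is cyclic, and hence so is $N$.

\emph{There are two nodal factors.} Let $\delta,\beta$ belong to the first. By the preceding cases, the map $\beta:N/\delta N\to N[\delta]$ is an isomorphism on the punctured spectrum. Both sides have depth two, so it is an isomorphism. Thus $\mathsf b$ identifies $N/\beta N$ with the $\be_+$-part. That part has only one nodal factor, so it is cyclic.

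\emph{A factor attached to a regular orbit is not smooth.} Take $c$ as in \ref{codim2} and put $x'=x/p^c$. Then $C/(\varpi',x')$ is a discrete valuation ring, and $C$ is regular at its generic point. So $N/(\varpi',x')N$ has rank one over it. Multiplication by $p^c$ embeds this module in $N/(\varpi'p^c,x)N$. Up to the invertible operator $U$, the element $x$ is the operator $S$, which is induced by a map of representations of $K$. By (P1), $N/(\varpi'p^c,x)N$ is therefore a localization of a direct summand of a successive extension of free $S_\infty/p$-modules. It has no embedded primes. So $N/(\varpi',x')N$ is torsion-free, hence cyclic, and so is $N$.
\end{proof}

\subsection{Interpolation and factorization}

\begin{Pt}
By (P2), \ref{invertible} and \ref{rigid}, for every $\nu$ there is an $A$-linear isomorphism
\begin{equation}\label{patched}
M^\nu\cong\big(\widehat{\textstyle\bigotimes}_{v|p}\Lambda^{\nu_v}\big)\hot B .
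\end{equation}
These modules account for all of $M=\be\bM(I^{(1)})$. Indeed, at each $v$ the operator $U$ identifies the parts of $\chi$ and $\chi^s$. The $\be_-$-part is the sum of the parts attached to the characters $\eta$ and of a part where $\delta$ is invertible, and $\mathsf b$ identifies the latter with a summand of the $\be_+$-part. Put $\pi_p=\be^\iota\pi(\bar r)$, so that $M\otimes_{R_\infty}k=(\pi_p^{I^{(1)}})^\vee$. This space is finite-dimensional, so $\pi_p$ is admissible.
\end{Pt}

\begin{Pt}
\emph{Proof of \ref{main} (i).} Suppose that $\bar r_v$ is not tr\`es ramifi\'e. The maps $\mathsf b$ at $v$ are surjective on $M$, and their kernels make up the $\delta$-torsion of the parts attached to characters $\eta$. By \eqref{patched} and \ref{steinberg} (iv), this torsion lies in $\fm_{R_\infty}M$. So the maps $\mathsf b$ are bijective on $M\otimes k$, and \eqref{morita} applies at $v$.

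Suppose that $\bar r_v$ is tr\`es ramifi\'e. By (G4), only one character $\eta$ contributes at $v$. By \ref{steinberg} (iv), it contributes a one-dimensional factor. After the twist making $\eta$ trivial, $\be_-$, $t$ and $z$ act on it by $1$, so it is $\cS(\bar r_v)$.

Combining \eqref{morita}, \eqref{patched} and \eqref{fibre}, we get $M\otimes k\cong\bigotimes_{v|p}\cS(\bar r_v)$. \qed
\end{Pt}

\begin{Lem}\label{flat}
For every $K_p$, the module $\be\bM(K_p)$ is flat over $R_\Sigma$.
\end{Lem}

\begin{proof}
An irreducible representation of $GL_2(\mathbb F_q)$ over $k$ is either the summand cut out by $\be_\pm$ in a principal series, or the image of $S$ on a regular principal series. So, by (P1), the patched module of a Serre weight is the image of a product of elements $x_v$ or $y_v$ on a sum of local factors of modules $M^\nu/p$. By \eqref{patched}, it has the form $N\hot_kB/p$ with $N$ finite over $\widehat\bigotimes_{v|p}R_v$. It is therefore flat over $R_\Sigma/p$.

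By (P1) again, $\be\bM(K_p)/p$ is a successive extension of such modules. Hence $\be\bM(K_p)$, an increasing union of finite direct summands, is finite over $R_\infty$. It has no $p$-torsion, so the local criterion of flatness applies.
\end{proof}

\begin{Pt}
\emph{Proof of \ref{main} (ii).} By (P3) and (P5), the evaluation map
$$\big(\textstyle\bigotimes_wW_w\big)\otimes_{\otimes\fZ_w}\be\bM(K_p)\longrightarrow\bM(K_p)$$
is surjective. The target has no $SL_2(\bF_w)$-invariants. So the map factors through the quotient $\bN$ obtained by replacing each $W_w\otimes R_w$ with $\Pi_w$.

Each $\Pi_w$ is $\cO$-flat, because its $p$-torsion is killed by $\be_w$ and is therefore $SL_2(\bF_w)$-invariant. By \ref{flat}, for each $w$ the module $\bN$ is then the tensor product of $\Pi_w$ with a flat $R_w$-module. The group $SL_2(\bF_w)$ is generated by two compact subgroups, so taking its invariants commutes with flat base change. Hence $\bN$ has no $SL_2(\bF_w)$-invariants.

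The kernel of $\bN\to\bM(K_p)$ is killed by $\be$. If it were non-zero, we could apply the $\be_w$ one at a time and stop just before reaching zero. This would give a non-zero subspace fixed by some $SL_2(\bF_w)$. So $\bN\cong\bM(K_p)$.

Reduce modulo the maximal ideal of $R_\infty$ and dualize. We obtain
$$\pi(\bar r)^{K_p}\cong\pi_p^{K_p}\otimes\textstyle\bigotimes_{w\in\Sigma}\pi_w .$$
This isomorphism is dual to the evaluation map, so it is natural with respect to $G_\Sigma$-equivariant maps. In particular it is compatible with shrinking $K_p$ and with the action of $G_p$. Passing to the union over $K_p$ completes the proof. \qed
\end{Pt}

\end{document}
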